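\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\V}{\mathcal V}
\newcommand{\Sol}{\mathcal S_\mu}
\newcommand{\MM}{\mathbb M}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\title{Existence and boundary higher integrability of very weak solutions for unsteady power-law fluids and parabolic $p$-Laplace systems}
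\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove existence and global higher integrability for \emph{very weak} solutions of
\[
u_t+\kappa\dv(u\otimes u)-\dv\A(x,t,Du)+\nabla\pi=0,\qquad \dv u=0,
\]
under the no-slip condition. The stress $\A$ is modelled on $|Du|^{p-2}Du+F$ and is only measurable in $(x,t)$. Let $\kappa=0$, let the domain be smooth and let $1<p<\infty$. For monotone $\A$, we show that a solution exists when $|F|^{1/(p-1)}\in L^q$ with $q$ slightly below $p$. We also show that every solution with $Du\in L^{p-\ve_0}$ inherits the integrability of the data for $|q-p|\le\ve_0$. The same proof solves the existence problem for the parabolic $p$-Laplace system below the duality exponent. For $\kappa=1$, we obtain existence for $p>\frac{3n+2}{n+2}$ and higher integrability for $p\ge\frac{3n+2}{n+2}$. In three dimensions, a Lipschitz boundary suffices when $\frac32\le p\le3$.

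The test functions are built with a single intrinsic scaling for the singular and degenerate cases. \emph{We place this scaling in the viscosity of a linear Stokes operator instead of in a covering by cylinders}, so that the boundary values and the divergence constraint are preserved together.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the motion of an incompressible power-law fluid,
\begin{equation}\label{fluid}
\left\{\begin{array}{ll}
u_t+\kappa\dv(u\otimes u)-\dv\A(x,t,Du)+\nabla\pi=0,\quad \dv u=0&\text{on }\Om\times(0,T),\\
u=0&\text{on }\partial\Om\times(0,T),\\
u(\cdot,0)=u_0&\text{on }\Om,
\end{array}\right.
\end{equation}
where $Du$ is the symmetric gradient and $\kappa\in\{0,1\}$. The model stress is $|Du|^{p-2}Du+F$, so the external force $\dv F$ is included in $\A$. With the same initial and boundary conditions, we also treat the parabolic $p$-Laplace type system
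\begin{equation}\label{plap}
u_t-\dv\A(x,t,\nabla u)=0\qquad\text{on }\Om\times(0,T).
\end{equation}

The theory of \emph{weak solutions} needs $F\in L^{p'}$, which gives $Du\in L^p$ and makes $u$ an admissible test function. The equations remain meaningful if $F\in L^{q/(p-1)}$ and $Du\in L^q$ with $q$ somewhat smaller than $p$. One then speaks of \emph{very weak solutions}. Two questions arise: whether they exist, and whether they are as integrable as the data allow.

For elliptic systems, the second question was answered by Iwaniec and Sbordone \cite{IS} and by Lewis \cite{Lewis}. For \eqref{plap} with $p>\frac{2n}{n+2}$, interior results are due to Kinnunen and Lewis \cite{KL0,KL} and boundary results to Adimurthi and Byun \cite{AB}. Adimurthi, Byun and Oh \cite{ABO} reached variable exponents that cross the value $2$. Their tool is a unified intrinsic scaling, combined with a truncation that keeps the boundary values.

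Less is known about existence. It was proved for elliptic systems by Bul\'\i\v cek and Schwarzacher \cite{BS}, and for steady fluids in \cite{BBS0,MS}. Bul\'\i\v cek, Burczak and Schwarzacher \cite{BBS} treated \eqref{plap} when $\A$ is linear at infinity, so that $p=2$, and pointed out that an existence theory for the parabolic $p$-Laplacian is missing. A partial result for the homogeneous equation with rough boundary data was obtained in \cite{ABK}.

For \eqref{fluid}, the pressure is an additional obstacle. It is nonlocal in space and irregular in time, and this conflicts with localization on intrinsic cylinders. The truncations of \cite{DRW,BDS}, which produce weak solutions for $p>\frac{2n}{n+2}$, work away from the boundary. For weak solutions, Bul\'\i\v cek, Kaplick\'y and Pra\v z\'ak \cite{BKP} used a Gehring argument in the time variable at $p=\frac{11}5$, $n=3$. Higher integrability of weak solutions, with variable exponents, appears in the work of Sin \cite{Sin1,Sin2}. We know of no existence or self-improvement theorem for \eqref{fluid} below the natural exponent when $p\ne2$. \emph{We prove both, up to the boundary, and we prove existence for \eqref{plap}. Without convection, every $1<p<\infty$ is allowed.} The same argument gives an estimate above the natural exponent up to the no-slip wall.

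As in \cite{ABO}, we truncate at an intrinsic scale and keep the boundary values. At the energy level $\alpha=\la^p$, the cylinders used there have radius $\alpha^{-\frac1p+\frac d2}\rho$ and length $\alpha^{-1+d}\rho^2$. Whatever the value of $d$ and the sign of $p-2$, these are natural cylinders for the operator
\[
\partial_t-\la^{p-2}\Delta .
\]
We work with this operator instead of cylinders. We write the equation as a linear Stokes system with viscosity $\mu=\la^{p-2}$, cut off its right-hand side at the level $\la$, and solve the linear system again. The result is a solenoidal test function with zero boundary values, and the linear $L^m$ estimates for it do not depend on $\la$. We then integrate over the levels, as in \cite{Lewis,KL,ABO}. Correcting a truncated field by a linear solution operator is in the spirit of \cite{IS} and of the commutator estimates in \cite{JRW}.

To prove existence, we show that the resulting level inequality can be localized and passes to the Young measure of an approximating sequence. A self-improvement argument \emph{on the Young measure at almost every point} shows that its $p$-th moment is finite, after which Minty's argument applies. Div-curl inequalities for Young measures were used for problems with rough data in \cite{DHM}.

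The paper is arranged as follows. Section \ref{s2} contains the assumptions and Section \ref{s3} the main theorems. Auxiliary results are in Section \ref{s4}. We construct the truncation in Section \ref{s5}, derive Caccioppoli type inequalities in Section \ref{s6} and improve the integrability in Section \ref{s7}. Section \ref{s8} identifies weak limits, and Section \ref{s9} completes the proofs.

\section{Preliminaries}\label{s2}

\subsection{Function spaces}
Let $\Om\subset\RR^n$, $n\ge2$, be a bounded domain, let $0<T<\infty$, and write $Q_\tau=\Om\times(0,\tau)$. We treat two cases at once.
\begin{description}
\item[Case (F), system \eqref{fluid}:] $\V$ is the space of solenoidal fields in $C_c^\infty(\Om;\RR^n)$, $D$ is the symmetric gradient and $\MM$ is the space of symmetric $n\times n$ matrices. Moreover, $\PP$ is the Helmholtz projection and $A$ is the Stokes operator.
\item[Case (P), system \eqref{plap}:] $\V=C_c^\infty(\Om;\RR^\ell)$, $D=\nabla$ and $\MM=\RR^{\ell\times n}$. Moreover, $\PP$ is the identity, $A$ is the Dirichlet Laplacian $-\Delta$, and $\kappa=0$.
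\end{description}
Let $X_m$ and $V_m$ be the closures of $\V$ in $L^m$ and $W^{1,m}$, for $1<m<\infty$. Our domains are Lipschitz, so in Case (F) the space $V_m$ consists of all solenoidal fields in $W^{1,m}_0$. By the inequalities of Korn and Poincar\'e, $\|Dy\|_m$ is an equivalent norm on $V_m$, and if $y\in V_m$ has $Dy\in L^q$ then $y\in V_q$. We also use the standard parabolic embedding
\begin{equation}\label{GN}
\iint_{Q_T}|y|^{p_\#}\,dz\le C\Big(\sup_t\|y(t)\|_2^2+\iint_{Q_T}|Dy|^p\,dz\Big)^{1+\frac pn},\qquad p_\#:=\frac{p(n+2)}n,
\end{equation}
for $y\in L^p(0,T;V_p)\cap L^\infty(0,T;L^2)$.

\subsection{Structure of the domain}
\begin{assumption}\label{dom}
Either $\partial\Om$ is smooth and $1<p<\infty$, or $\partial\Om$ is Lipschitz and $|\frac1p-\frac12|\le\frac1{2n}$.
\end{assumption}
This is assumed throughout. It gives access to the following known results.
\begin{theorem}\label{known}
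There is $r=r(\Om,p)>\max\{p,p'\}$ such that the following hold for all $m\in[r',r]$.
\begin{enumerate}
\item[(a)] $\PP$ is a bounded projection of $L^m$ onto $X_m$, and $X_m^*=X_{m'}$.
\item[(b)] $A$ is invertible on $X_m$ and $-A$ generates an analytic semigroup. These realizations are consistent, and those for $m$ and $m'$ are adjoint. For $g\in L^m(0,\infty;X_m)$, the solution of $Y'+AY=g$, $Y(0)=0$, satisfies $\|AY\|_{L^m(0,\infty;X_m)}\le C\|g\|_{L^m(0,\infty;X_m)}$.
\item[(c)] The domain of $A^{1/2}$ in $X_m$ is $V_m$, with equivalent norms.
\end{enumerate}
\end{theorem}
In Case (F), see \cite{Giga,GS} for smooth domains. For Lipschitz domains, see \cite{Shen,KW,Tol} if $n\ge3$ and \cite{GT} if $n=2$; all three statements are collected in \cite{Tol,GT}. In Case (P), see \cite{Lam} for (b) and \cite{JK,Shen2} for (c).

We fix such an $r$ and set
\begin{equation}\label{sigma}
a:=\max\{1,p-1\},\qquad b:=\min\{1,p-1\},\qquad \sigma:=\min\{br-p,\ p-ar'\}.
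\end{equation}
Since $p/b=\max\{p,p'\}$ and $p/a=\min\{p,p'\}$, we have $0<\sigma<1$.

\subsection{Structure of the operator}
We measure a pair $(\xi,\gamma)\in\MM\times\MM$ by
\[
N(\xi,\gamma):=\max\big\{|\xi|,|\gamma|^{\frac1{p-1}}\big\}.
\]
The map $\A:Q_T\times\MM\to\MM$ is a Carath\'eodory function. For a constant $\La\ge1$ and a measurable $h\ge0$, it satisfies
\begin{equation}\label{struct}
N(\xi,\A(z,\xi))^p\le\La\,\A(z,\xi):\xi+h(z)^p\qquad\text{for a.e. }z\text{ and all }\xi.
\end{equation}
This is a compact form of the usual growth and coercivity conditions. In particular, it implies $N(\xi,\A(z,\xi))\le C(|\xi|+h(z))$. An example is
\begin{equation}\label{model}
\A(z,\xi)=c(z)(\delta^2+|\xi|^2)^{\frac{p-2}2}\xi+F(z),\qquad h=C\big(\delta+|F|^{\frac1{p-1}}\big),
\end{equation}
where $\delta\ge0$ and $c$ is measurable and lies between two positive constants. For the existence theorems only, we use one of the conditions
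\begin{align}
(\A(z,\xi)-\A(z,\eta)):(\xi-\eta)&\ge0,\label{mono}\\
(\A(z,\xi)-\A(z,\eta)):(\xi-\eta)&\ge c_0|\xi-\eta|^p,\qquad c_0>0.\label{umono}
\end{align}
The example \eqref{model} satisfies \eqref{mono}, and it satisfies \eqref{umono} if $p\ge2$.

\subsection{Definition of very weak solution}
\begin{definition}
A pair $(u,G)$ is a \emph{flow with initial value} $u_0\in L^1(\Om)$ if $u\in L^m(0,T;V_m)$ and $G\in L^m(Q_T;\MM)$ for some $m>1$, and if for every $\psi\in\V$,
\[
\int_\Om u(\tau)\cdot\psi\,dx+\iint_{Q_\tau}G:D\psi\,dz=\int_\Om u_0\cdot\psi\,dx\qquad\text{for a.e. }\tau\in(0,T).
\]
We call $u$ a \emph{very weak solution} if $(u,\A(\cdot,Du)-\kappa\,u\otimes u)$ is a flow with initial value $u_0$. It is a \emph{weak solution} if in addition $Du\in L^p(Q_T)$.
\end{definition}

\begin{definition}
The class $\I_q$ consists of those $u_0\in L^1(\Om)$ for which
\[
[u_0]_q:=\inf\Big\{\iint_{Q_T}N(DU,G_U)^q\,dz:\ (U,G_U)\text{ is a flow with initial value }u_0\Big\}<\infty.
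\]
\end{definition}
The constant flow $(u_0,0)$ shows that $V_q\subset\I_q$. Solving the problem with $\kappa=0$ and $\A(\xi)=|\xi|^{p-2}\xi$ shows that $X_2\subset\I_q$ for $q\le p$.

\subsection{Notation}
\begin{enumerate}
\item[(i)] We write $z=(x,t)$. Double integrals without a domain are taken over $Q_T$.
\item[(ii)] Unless stated otherwise, constants depend only on $n,\ell,\Om,p,\La$. The number $\ve_0\in(0,\sigma/2]$ has the same dependence and will be decreased finitely many times.
\item[(iii)] $M$ is the Hardy--Littlewood maximal operator in the variable $x$, applied to extensions by zero.
\item[(iv)] We set $p_c:=\frac{3n+2}{n+2}$. Note that $p_c\ge2$, and that $p>p_c$ if and only if $2p'<p_\#$.
\item[(v)] For $\la>0$ and $s>0$ we set $e_\la(s):=s^p\min\{(s/\la)^\sigma,(\la/s)^\sigma\}$, and $e_\la(0):=0$.
\end{enumerate}

\section{Main Theorems}\label{s3}

There is a constant $\ve_0=\ve_0(n,\ell,\Om,p,\La)>0$ for which the following three theorems hold.

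\begin{theorem}[Existence]\label{T1}
Consider \eqref{fluid} with $\kappa=0$, or \eqref{plap}. Suppose that $\A$ satisfies \eqref{struct} and \eqref{mono}. If $p-\ve_0\le q<p$, $h\in L^q(Q_T)$ and $u_0\in\I_q$, then there exists a very weak solution $u\in L^q(0,T;V_q)$.
\end{theorem}

\begin{theorem}[Higher integrability]\label{T2}
Consider \eqref{fluid} with $\kappa=0$, or \eqref{plap}. Suppose that $\A$ satisfies \eqref{struct}. Let $|q-p|\le\ve_0$, $h\in L^q(Q_T)$ and $u_0\in\I_q$. Then every very weak solution with $Du\in L^{p-\ve_0}(Q_T)$ satisfies
\[
\iint_{Q_T}|Du|^q\,dz\le C\Big(\iint_{Q_T}h^q\,dz+[u_0]_q\Big).
\]
\end{theorem}

\begin{theorem}[Flows with convection]\label{T3}
Consider \eqref{fluid} with $\kappa=1$. Suppose that $\A$ satisfies \eqref{struct} with $h\in L^q(Q_T)$ and $|q-p|\le\ve_0$.
\begin{enumerate}
\item[(i)] If $p>p_c$, $q<p$ and \eqref{umono} holds, then for every $u_0\in X_2$ there exists a very weak solution $u\in L^q(0,T;V_q)\cap L^{2p'}(Q_T)$.
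\item[(ii)] Let $p\ge p_c$, and let $u\in L^\infty(0,T;L^2)$ be a very weak solution with $Du\in L^{p-\ve_0}(Q_T)$. If $p=p_c$, assume also that $u\in C([0,T];L^2)$. Then $Du\in L^q(\Om\times(\tau,T))$ for every $\tau\in(0,T)$. If $u_0\in\I_q$, then $Du\in L^q(Q_T)$.
\end{enumerate}
\end{theorem}

\begin{remark}
No smallness of the data or of $T$ is required, and $\ve_0$ does not depend on them. The continuity assumed for $p=p_c$ is automatic for weak solutions when $h\in L^p$, because \eqref{GN} then gives $u_t\in L^{p'}(0,T;V_p^*)$. For $n=3$ and a Lipschitz domain, part (ii) covers $\frac{11}5\le p\le3$.
\end{remark}

\begin{remark}
The condition $u_0\in\I_q$ in Theorems \ref{T1} and \ref{T2} is necessary, since a solution with $Du\in L^q$ is itself a competitor for $[u_0]_q$. We do not address uniqueness for $q<p$, or existence with convection for $p\le p_c$.
\end{remark}

\section{Some useful lemmas}\label{s4}

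The structure condition is stable under shifts.

\begin{lemma}\label{shift}
There are constants $\La_*,c_*\ge1$, depending only on $p$ and $\La$, with the following property. If $N(\xi,\gamma)^p\le\La\gamma:\xi+h^p$, then for all $\eta,\zeta\in\MM$,
\[
N(\xi-\eta,\gamma-\zeta)^p\le\La_*(\gamma-\zeta):(\xi-\eta)+c_*^p\big(h+N(\eta,\zeta)\big)^p.
\]
\end{lemma}
\begin{proof}
Put $N_1=N(\xi-\eta,\gamma-\zeta)$ and $N_2=N(\eta,\zeta)$. Then $N_1^p\le c(p)(N(\xi,\gamma)^p+N_2^p)$ and
\[
\gamma:\xi\le(\gamma-\zeta):(\xi-\eta)+N_1^{p-1}N_2+N_2^{p-1}N_1+N_2^p.
\]
Combine these with the hypothesis and absorb $N_1$ by Young's inequality.
\end{proof}

The next lemma is a standard consequence of Theorem \ref{known}. We include the proof because the independence of $\mu$ and $T$ is essential.

\begin{lemma}\label{lin}
For $\mu>0$ and $f\in L^{r'}(Q_T;\MM)$, there is a unique $y=:\Sol f\in L^{r'}(0,T;V_{r'})$ such that $(y,\mu Dy+f)$ is a flow with zero initial value. With a constant $K$ independent of $\mu$ and $T$,
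\begin{equation}\label{CZ}
\mu\|D\Sol f\|_{L^m(Q_T)}\le K\|f\|_{L^m(Q_T)}\qquad\text{for all }m\in[r',r].
\end{equation}
\end{lemma}
\begin{proof}
We have $\int Dy:D\psi=c\int\nabla y:\nabla\psi$ for $\psi\in\V$, with $c=\frac12$ in Case (F) and $c=1$ in Case (P). After rescaling time by the factor $c\mu$ and extending $f$ by zero, it suffices to treat $y'+Ay=\PP\dv f$ on $(0,\infty)$.

Let $f$ be smooth with compact support and put $g=A^{-1/2}\PP\dv f$. For $\phi\in X_{m'}$, Theorem \ref{known}(c) gives
\[
\Big|\int_\Om g\cdot\phi\,dx\Big|=\Big|\int_\Om f:\nabla A^{-1/2}\phi\,dx\Big|\le C\|f\|_m\|\phi\|_{m'}.
\]
Hence $\|g(t)\|_m\le C\|f(t)\|_m$. Let $Y'+AY=g$ with $Y(0)=0$. Then $y=A^{1/2}Y$ solves the problem, and by (c) and (b), $\|\nabla y\|_{L^m}\le C\|AY\|_{L^m}\le C\|f\|_{L^m}$. Density gives existence and \eqref{CZ}. Interpolation between $r'$ and $r$ makes $K$ independent of $m$.

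For uniqueness, let $f=0$. By density we may test with $\psi=A^{-1}\phi\in V_r$, where $\phi\in X_r$. Since $\int\nabla y:\nabla\psi=\int y\cdot\phi$, the function $Y=A^{-1}y$ is a strong solution of $Y'+AY=0$, $Y(0)=0$, in $X_{r'}$. Thus $Y=0$.
\end{proof}

We shall also use the classical energy identity. If $(y,G)$ is a flow with zero initial value and $Dy,G\in L^2(Q_T)$, then $y\in C([0,T];X_2)$ and
\begin{equation}\label{energy}
\frac12\|y(\tau)\|_2^2+\iint_{Q_\tau}G:Dy\,dz=0\qquad\text{for all }\tau\in[0,T].
\end{equation}

\begin{lemma}\label{comp}
Let $r'<m\le r$.
\begin{enumerate}
\item[(i)] If $(y_k,G_k)$ are flows with $Dy_k$ and $G_k$ bounded in $L^m(Q_T)$, then $(y_k)$ is precompact in $L^m(Q_T)$.
\item[(ii)] If $f_k\rightharpoonup0$ in $L^m(Q_T)$ and all $f_k$ vanish on an open set $O\subset Q_T$, then $D\Sol f_k\to0$ in $L^{r'}(O)$.
\end{enumerate}
\end{lemma}
\begin{proof}
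\begin{description}
\item[Proof of (i):] The derivatives $\partial_ty_k$ are bounded in $L^m(0,T;V_{m'}^*)$. The embedding $V_m\subset X_m$ is compact, and $X_m\to V_{m'}^*$ is injective by Theorem \ref{known}(a). So the Aubin--Lions lemma applies.
\item[Proof of (ii):] By Lemma \ref{lin} and (i), the functions $y_k=\Sol f_k$ tend to zero weakly in $L^m(0,T;V_m)$ and strongly in $L^m(Q_T)$. In Case (P), they solve a heat equation in $O$, so $Dy_k\to0$ locally uniformly in $O$.

In Case (F), the vorticities $\partial_iy_k^j-\partial_jy_k^i$ solve a heat equation in $O$ and tend weakly to zero. Hence they tend to zero in $C^\infty_{\rm loc}(O)$, and so does $\Delta y_k^j=\sum_i\partial_i(\partial_iy_k^j-\partial_jy_k^i)$. Interior estimates for the Laplacian on time slices now give $Dy_k\to0$ in $L^m_{\rm loc}(O)$.

In both cases $Dy_k$ is bounded in $L^m(Q_T)$ and $m>r'$. H\"older's inequality gives the claim.\qedhere
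\end{description}
\end{proof}

The last lemma is a variant of Hedberg's inequality \cite{Hed}. Let $\Gamma$ denote the fundamental solution of $\Delta$ in $\RR^n$.

\begin{lemma}\label{hed}
In Case (F), let $u\in V_m\cap L^2(\Om)$ for some $m>1$, and let $k\ge0$. Then
\[
|u|\le k+C\,\|(|u|-k)_+\|_2^{\frac2{n+2}}\,M(Du)^{\frac n{n+2}}\qquad\text{a.e. in }\Om.
\]
\end{lemma}
\begin{proof}
The zero extension satisfies $\Delta u=2\dv Du$ in $\RR^n$, so $u^i=2\sum_j\partial_j\Gamma*(Du)_{ij}$. The average of $\nabla\Gamma$ over $B_\rho(x)$ equals $\nabla\Gamma(x)$ if $|x|>\rho$, and is bounded by $C\rho^{1-n}$ otherwise. Consequently,
\[
|u(x)|\le C\int_{B_\rho(x)}\frac{|Du(y)|}{|x-y|^{n-1}}\,dy+\frac1{|B_\rho|}\int_{B_\rho(x)}|u|\,dy
\le C\rho\,M(Du)(x)+k+C\rho^{-\frac n2}\|(|u|-k)_+\|_2 .
\]
Minimize over $\rho>0$.
\end{proof}

\section{Method of intrinsic truncation}\label{s5}

In this section and the next, $(u,G)$ is a flow with zero initial value, and $H\in L^{p-\sigma}(Q_T)$ is any function with $H\ge N(Du,G)$. For $\la>0$, we define
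\[
\mu:=\la^{p-2},\qquad E_\la:=\{z\in Q_T:H(z)\le\la\},\qquad \E(\la):=\iint e_\la(H)\,dz<\infty.
\]
Let $\chi$ and $\chi^c$ be the characteristic functions of the \emph{good set} $E_\la$ and of its complement in $Q_T$.

Since $p-\sigma\ge ar'$, both $Du$ and $G$ belong to $L^{r'}$. By the uniqueness in Lemma \ref{lin}, we have $u=\Sol f$ with $f:=G-\mu Du$. We define the truncation and its remainder by
\begin{equation}\label{trunc}
v_\la:=\Sol(\chi f),\qquad w_\la:=\Sol(\chi^cf)=u-v_\la .
\end{equation}
Their fluxes are $G_v:=\mu Dv_\la+\chi f$ and $G_w:=\mu Dw_\la+\chi^cf$. With $R:=\chi Du-Dv_\la$, we have
\begin{equation}\label{R}
\begin{aligned}
Dv_\la&=\chi Du-R,&\qquad G_v&=\chi G-\mu R,\\
Dw_\la&=\chi^cDu+R,&\qquad G_w&=\chi^cG+\mu R.
\end{aligned}
\end{equation}
The first line will bound $R$ in $L^r$, and the second will bound it in $L^{r'}$.

\subsection{Preliminary estimates for the test function}
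The intrinsic choice of $\mu$ enters through the following pointwise bounds.

\begin{lemma}\label{point}
The function $\Psi:=|Du|+|G|/\mu$ satisfies $|f|\le\mu\Psi$ and
\[
\Big(\frac\Psi\la\Big)^r\le2^r\la^{-p}e_\la(H)\quad\text{on }E_\la,\qquad
\Big(\frac\Psi\la\Big)^{r'}\le2^r\la^{-p}e_\la(H)\quad\text{on }Q_T\setminus E_\la.
\]
\end{lemma}
\begin{proof}
We have $\Psi/\la\le H/\la+(H/\la)^{p-1}$. This is at most $2(H/\la)^b$ on $E_\la$ and at most $2(H/\la)^a$ elsewhere. By \eqref{sigma}, $br\ge p+\sigma$ and $ar'\le p-\sigma$. Finally, $\la^{-p}e_\la(H)$ equals $(H/\la)^{p+\sigma}$ on $E_\la$ and $(H/\la)^{p-\sigma}$ elsewhere.
\end{proof}

\subsection{Crucial estimates for the test function}
\begin{lemma}\label{crucial}
For every $\la>0$, there holds
\begin{gather}
\iint\big(|R|^p+|\mu R|^{p'}\big)\,dz\le C\E(\la),\qquad \iint|Dw_\la|^{r'}\,dz\le C\la^{r'-p}\E(\la),\label{c1}\\
\iint\Big(\big|G_v:Dv_\la-\chi\,G:Du\big|+\big|G_w:Dw_\la-\chi^c\,G:Du\big|\Big)\,dz\le C\E(\la).\label{c2}
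\end{gather}
\end{lemma}
\begin{proof}
Put $\Theta=\la^{-p}\E(\la)$. Lemma \ref{point} gives
\[
\|\chi\Psi\|_r\le C\la\Theta^{1/r},\qquad\|\chi^c\Psi\|_{r'}\le C\la\Theta^{1/r'}.
\]
By \eqref{CZ}, we have $\|Dv_\la\|_r\le K\|\chi\Psi\|_r$ and $\|Dw_\la\|_{r'}\le K\|\chi^c\Psi\|_{r'}$. Hence \eqref{R} yields
\[
\|R\|_r\le C\la\Theta^{1/r},\qquad\|R\|_{r'}\le C\la\Theta^{1/r'}.
\]
Since $s^m\le s^r+s^{r'}$ for $s\ge0$ and $m\in[r',r]$, it follows that
\begin{equation}\label{Rm}
\iint|R/\la|^m\,dz\le C\Theta\qquad\text{for all }m\in[r',r].
\end{equation}
\begin{description}
\item[Estimate \eqref{c1}:] Use \eqref{Rm} with $m=p$ and $m=p'$, noting that $(\mu\la)^{p'}=\la^p$. The bound for $Dw_\la$ was obtained above.
\item[Estimate \eqref{c2}:] By \eqref{R}, the integrand is at most $\mu\Psi|R|+2\mu|R|^2$. Using \eqref{Rm} with $m=2$, we bound its integral by
\[
\mu\|\chi\Psi\|_r\|R\|_{r'}+\mu\|\chi^c\Psi\|_{r'}\|R\|_r+2\mu\|R\|_2^2\le C\mu\la^2\Theta=C\E(\la).\qedhere
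\]
\end{description}
\end{proof}

\section{Caccioppoli type inequalities}\label{s6}

\begin{lemma}\label{cac}
There is a constant $C_1$ such that the following hold for every $\la>0$.
\begin{enumerate}
\item[(i)] For every $\tau\in[0,T]$,
\begin{equation}\label{low}
\frac12\|v_\la(\tau)\|_2^2+\iint_{Q_\tau\cap\{H\le\la\}}G:Du\,dz\le C_1\E(\la).
\end{equation}
\item[(ii)] If $H\in L^p(Q_T)$, then $u\in C([0,T];X_2)$ and $(u,G)$ satisfies the energy identity \eqref{energy}.
\item[(iii)] If $H\in L^p(Q_T)$, then
\begin{equation}\label{high}
\iint_{\{H>\la\}}G:Du\,dz\le C_1\E(\la).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
\begin{description}
\item[Proof of (i):] The function $\chi f$ is bounded, so $Dv_\la,G_v\in L^r\subset L^2$. Apply \eqref{energy} to $(v_\la,G_v)$ and use \eqref{c2}.
\item[Proof of (ii):] Since $e_\la(H)\le H^p$, dominated convergence gives $\E(\la)\to0$ as $\la\to\infty$. By \eqref{R} and \eqref{c1}, $Dv_\la\to Du$ in $L^p$ and $G_v\to G$ in $L^{p'}$. Applying \eqref{energy} to $v_\la-v_{\la'}$ shows that $v_\la$ is a Cauchy family in $C([0,T];X_2)$. Its limit is $u$, and we may pass to the limit in \eqref{energy} for $(v_\la,G_v)$.
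\item[Proof of (iii):] By \eqref{R} and \eqref{c1}, $N(Dw_\la,G_w)\in L^p$. Part (ii), applied to the flow $(w_\la,G_w)$, gives $\iint G_w:Dw_\la\,dz\le0$. Now use \eqref{c2}.\qedhere
\end{description}
\end{proof}

We record a consequence that will control the convective term.

\begin{lemma}\label{emb}
Let $1\le\beta<p_\#$. There is $\ve=\ve(\beta)\in(0,\sigma/2]$ with the following property. If $p-\ve\le q\le p$ and $\iint N(Du,G)^q\,dz\le L$, then $\|u\|_{L^\beta(Q_T)}\le C(\beta,L,T)$.
\end{lemma}
\begin{proof}
Take $H=N(Du,G)$. Since $0\le p-q\le\sigma$, both $\E(\la)$ and $\iint_{E_\la}H^p\,dz$ are at most $\la^{p-q}L$. For $\la\ge1$, the estimates \eqref{low}, \eqref{R} and \eqref{c1} give
\[
\sup_t\|v_\la(t)\|_2^2+\iint|Dv_\la|^p\,dz\le C\la^{p-q}L,\qquad\iint|w_\la|^{r'}\,dz\le C\la^{r'-q}L\le C\la^{-\frac\sigma2}L.
\]
Here we used $r'\le p-\sigma$. For $s\ge1$, choose $\la=s^{2p_\#/\sigma}$. By \eqref{GN} and Chebyshev's inequality,
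\[
|\{|u|>2s\}|\le|\{|v_\la|>s\}|+|\{|w_\la|>s\}|\le C(L)\,s^{-p_\#}\la^{(p-q)(1+\frac pn)}.
\]
The total exponent of $s$ is less than $-\beta$ once $p-q$ is small enough.
\end{proof}

\section{A Gehring type lemma and the a priori estimate}\label{s7}

By a \emph{weight} we mean a locally Lipschitz function $\om:(0,\infty)\to(0,\infty)$ with $s|\om'(s)|\le\ve_0\,\om(s)$. It is a \emph{lower weight} if it is non-increasing and $\om(\infty)=0$. It is an \emph{upper weight} if it is non-decreasing and $\om(0+)=0$. We put $\om(0):=\om(0+)$ and $\Phi(s):=s^p\om(s)$, with the convention $0\cdot\infty=0$. Then
\begin{equation}\label{wt}
\om(\la)\le\om(s)\max\{\la/s,s/\la\}^{\ve_0},\qquad r'\le\frac{s\Phi'(s)}{\Phi(s)}\le p+1.
\end{equation}

The following lemma is stated on a general measure space because we shall also apply it to Young measures.

\begin{lemma}\label{geh}
Let $(Z,\nu)$ be a finite measure space, let $H,g:Z\to[0,\infty)$ be measurable, and let $C_0\ge1$. Put $Z_\la=\{H\le\la\}$ if $\om$ is a lower weight, and $Z_\la=\{H>\la\}$ if $\om$ is an upper weight. Suppose that
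\begin{equation}\label{lev}
\int_{Z_\la}H^p\,d\nu\le C_0\int_Ze_\la(H)\,d\nu+\int_{Z_\la}g^p\,d\nu\qquad\text{for a.e. }\la>0.
\end{equation}
If $\ve_0\le\sigma/(8C_0)$ and $\int_Z\Phi(H)\,d\nu<\infty$, then
\[
\int_Z\Phi(H)\,d\nu\le2\int_Zg^p\om(H)\,d\nu.
\]
\end{lemma}
\begin{proof}
Multiply \eqref{lev} by $|\om'(\la)|$ and integrate over $(0,\infty)$. In both cases, $\int_0^\infty|\om'(\la)|\chi_{Z_\la}\,d\la=\om(H)$. By \eqref{wt},
\[
\int_0^\infty|\om'(\la)|e_\la(s)\,d\la\le\ve_0\Phi(s)\int_0^\infty\min\Big\{\frac s\la,\frac\la s\Big\}^{\sigma-\ve_0}\frac{d\la}\la=\frac{2\ve_0}{\sigma-\ve_0}\Phi(s)\le\frac{\Phi(s)}{2C_0}.
\]
So the first term on the right-hand side can be absorbed.
\end{proof}

\begin{proposition}\label{apriori}
There are $\ve_0,\delta_0>0$ such that the following holds. Let $(u,G)$ be a flow with zero initial value and $N(Du,G)\in L^{p-\ve_0}(Q_T)$. Suppose that
\[
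N(Du,G)^p\le\La\,G:Du+\big(h+\delta_0M(Du)\big)^p\qquad\text{a.e. in }Q_T,
\]
where $0\le h\in L^q(Q_T)$ and $|q-p|\le\ve_0$. Then
\[
\iint N(Du,G)^q\,dz\le C\iint h^q\,dz.
\]
\end{proposition}
\begin{proof}
Put $g=h+\delta_0M(Du)$ with $\delta_0\le1$, and $H=\max\{N(Du,G),g\}$. Then $H\in L^{p-\ve_0}$ and $H^p\le\La G:Du+2g^p$. By \eqref{low}, the inequality \eqref{lev} holds on the sets $\{H\le\la\}$, with $C_0=\max\{1,\La C_1\}$ and with $2g^p$ in place of $g^p$. By \eqref{high}, the same is true on $\{H>\la\}$ if $H\in L^p$. We take $\ve_0\le\sigma/(8C_0)$.

Let $\om$ be a weight for which Lemma \ref{geh} applies. Distinguishing the cases $g\le H/8$ and $H/8<g\le H$, we get $g^p\om(H)\le\frac18\Phi(H)+8\Phi(g)$ from \eqref{wt}. Therefore
\begin{equation}\label{a1}
\iint\Phi(H)\,dz\le64\iint\Phi(g)\,dz\le2^{p+7}\iint\Big(\Phi(h)+\delta_0\Phi(M(Du))\Big)\,dz.
\end{equation}
On each time slice we have $|\{M(Du)>\la\}|\le C\la^{-1}\int_{\{|Du|>\la/2\}}|Du|\,dx$. Moreover, \eqref{wt} gives $\int_0^{2s}\Phi'(\la)\la^{-1}d\la\le C\Phi(s)/s$. Hence
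\[
\iint\Phi(M(Du))\,dz\le C\iint\Phi(|Du|)\,dz\le C\iint\Phi(H)\,dz,
\]
with $C$ independent of $\om$. For small $\delta_0$, we conclude from \eqref{a1} that
\begin{equation}\label{a2}
\iint\Phi(H)\,dz\le C\iint\Phi(h)\,dz.
\end{equation}
It remains to choose the weight. Let $k>0$.
\begin{description}
\item[Case $q\le p$:] Take the lower weight $\om(s)=s^{q-p}\min\{1,(s/k)^{p-\ve_0-q}\}$. Then $\Phi(s)\le C(k)s^{p-\ve_0}$, so $\iint\Phi(H)\,dz<\infty$. Since $\Phi(s)\nearrow s^q$ as $k\to\infty$, the claim follows from \eqref{a2}.
\item[Case $q>p$:] The first case, with exponent $p$, gives $H\in L^p$. Take the upper weight $\om(s)=\min\{s,k\}^{q-p}$. Again $\iint\Phi(H)\,dz<\infty$ and $\Phi(s)\nearrow s^q$, so \eqref{a2} gives the claim.\qedhere
\end{description}
\end{proof}

\section{Identification of weak limits}\label{s8}

\begin{proposition}\label{limit}
Let $\A$ satisfy \eqref{struct} and \eqref{mono}, with $h$ finite a.e., and let $p-\ve_0\le q\le p$. Let $(u_k,G_k)$ be flows with a common initial value. Suppose that
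\[
u_k\rightharpoonup u\ \text{ in }L^q(0,T;V_q),\qquad G_k\rightharpoonup G\ \text{ in }L^{\frac q{p-1}}(Q_T),\qquad G_k-\A(\cdot,Du_k)\to B\ \text{ in measure}.
\]
Then $(u,G)$ is a flow with the same initial value, and $G=\A(\cdot,Du)+B$ a.e.
\end{proposition}
\begin{proof}
The first assertion follows from linearity. Put
\[
\xi_k=Du_k-Du,\qquad\gamma_k=G_k-G,\qquad H_k=N(\xi_k,\gamma_k),\qquad\bar\A=G-B.
\]
Then $(u_k-u,\gamma_k)$ is a flow with zero initial value, and $H_k$ is bounded in $L^q$.

Along a subsequence, $(\xi_k,\gamma_k)$ generates a Young measure $(\nu_z)$ on $\MM\times\MM$, see \cite{Mul}. For a.e. $z$, the probability measure $\nu_z$ has barycentre zero and satisfies $\int N^q\,d\nu_z<\infty$. By the convergence in measure,
\begin{equation}\label{supp}
\bar\A(z)+\gamma=\A(z,Du(z)+\xi)\qquad\text{for }\nu_z\text{-a.e. }(\xi,\gamma).
\end{equation}
Lemma \ref{shift} then gives, with $g:=c_*(h+N(Du,\bar\A))$,
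\begin{equation}\label{ymstruct}
N(\xi,\gamma)^p\le\La_*\,\gamma:\xi+g(z)^p\qquad\text{for }\nu_z\text{-a.e. }(\xi,\gamma).
\end{equation}

\begin{description}
\item[Step 1: localization.] Fix $\la>0$ and an open box $O\Subset Q_T$, and let $\mu=\la^{p-2}$. We claim that
\begin{equation}\label{loc}
\iint_{O\cap\{H_k\le\la\}}\gamma_k:\xi_k\,dz\le C_2\iint_Oe_\la(H_k)\,dz+o(1)\qquad\text{as }k\to\infty,
\end{equation}
where $C_2$ does not depend on $\la$ or $O$.

Put $f_k=\gamma_k-\mu\xi_k$. Then $\xi_k=D\Sol f_k$, and $f_k\rightharpoonup0$ in $L^m$ with $m=q/a\in(r',2]$. Consider
\[
\rho_k:=D\Sol(\chi_Of_k)-\chi_O\xi_k .
\]
It equals $-D\Sol(\chi_{Q_T\setminus O}f_k)$ on $O$, and $D\Sol(\chi_Of_k)$ on $Q_T\setminus\overline O$. By Lemma \ref{comp}(ii), $\rho_k\to0$ in $L^{r'}(Q_T)$.

Let $\chi_k$ and $\chi_k'$ be the characteristic functions of $O\cap\{H_k\le\la\}$ and $O\cap\{H_k>\la\}$. Define $v_k=\Sol(\chi_kf_k)$ and $R_k=\chi_k\xi_k-Dv_k$. Since $\chi_k+\chi_k'=\chi_O$, we have
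\[
R_k=D\Sol(\chi_k'f_k)-\chi_k'\xi_k-\rho_k .
\]
With $\Psi_k=|\xi_k|+|\gamma_k|/\mu$, the estimate \eqref{CZ} gives $\|R_k\|_{r'}\le(1+K)\|\chi_k'\Psi_k\|_{r'}+\|\rho_k\|_{r'}$.

The flux of $v_k$ is $\chi_k\gamma_k-\mu R_k$. Thus \eqref{energy} gives $\iint(\chi_k\gamma_k-\mu R_k):(\chi_k\xi_k-R_k)\,dz\le0$, and therefore
\[
\iint\chi_k\,\gamma_k:\xi_k\,dz\le\mu\iint\chi_k\Psi_k|R_k|\,dz\le\mu\|\chi_k\Psi_k\|_r\Big((1+K)\|\chi_k'\Psi_k\|_{r'}+\|\rho_k\|_{r'}\Big).
\]
The pointwise bounds of Lemma \ref{point} and the bound $\chi_k\Psi_k\le2\la$ now yield \eqref{loc}.

\item[Step 2: passage to the Young measure.] For all but countably many $\la$, we have $\iint\nu_z(\{N=\la\})\,dz=0$. Fix such a $\la$. The function $\chi_{\{N\le\la\}}\,\gamma:\xi$ is bounded, and it is continuous off $\{N=\la\}$. The functions $e_\la(H_k)\le\la^\sigma H_k^{p-\sigma}$ are equi-integrable, because $q>p-\sigma$. So we may pass to the limit in \eqref{loc}. Since $O$ is arbitrary, Lebesgue's differentiation theorem gives
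\begin{equation}\label{ymlow}
\int_{\{N\le\la\}}\gamma:\xi\,d\nu_z\le C_2\int e_\la(N)\,d\nu_z
\end{equation}
for a.e. $z$. By Fubini's theorem, for a.e. $z$ the inequality \eqref{ymlow} holds for a.e. $\la>0$.

\item[Step 3: self-improvement at a point.] Fix $z$ for which all of the above holds. By \eqref{ymstruct} and \eqref{ymlow}, the measure $\nu_z$ satisfies \eqref{lev} on the sets $\{N\le\la\}$, with $H=N$, the constant $g(z)$ and $C_0=\max\{1,\La_*C_2\}$. We decrease $\ve_0$ so that $\ve_0\le\sigma/(8C_0)$, and apply Lemma \ref{geh} with $\om(s)=\min\{1,(s/j)^{-\ve_0}\}$. This is allowed because $\int N^{p-\ve_0}d\nu_z<\infty$. Letting $j\to\infty$, we find
\[
\int N^p\,d\nu_z\le2g(z)^p<\infty .
\]
Since $|\gamma:\xi|\le N^p$ and $e_\la(N)\le N^p$, we may now let $\la\to\infty$ in \eqref{ymlow}. This gives $\int\gamma:\xi\,d\nu_z\le0$.

\item[Step 4: Minty's argument.] Let $\eta\in\MM$. By \eqref{mono}, \eqref{supp}, the vanishing of the barycentre and Step 3,
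\[
0\le\int\big(\bar\A(z)+\gamma-\A(z,\eta)\big):\big(Du(z)+\xi-\eta\big)\,d\nu_z\le\big(\bar\A(z)-\A(z,\eta)\big):(Du(z)-\eta).
\]
Take $\eta=Du(z)-s\zeta$ with $\zeta\in\MM$ arbitrary, divide by $s>0$ and let $s\searrow0$. This gives $\bar\A(z)=\A(z,Du(z))$.\qedhere
\end{description}
\end{proof}

\section{Proof of the main theorems}\label{s9}

Propositions \ref{apriori} and \ref{limit} will be used with $\La$ and with the constant $\La_*$ of Lemma \ref{shift}. We take $\ve_0$ and $\delta_0$ small enough for both.

\subsection{Proof of Theorem \ref{T2}}
Let $(U,G_U)$ be a flow with initial value $u_0$ and $N(DU,G_U)\in L^q$. Put $\tilde u=u-U$ and $\tilde G=\A(\cdot,Du)-G_U$. This is a flow with zero initial value, and $N(D\tilde u,\tilde G)\in L^{p-\ve_0}$. By Lemma \ref{shift}, it satisfies the hypothesis of Proposition \ref{apriori} with $\La_*$ and $c_*(h+N(DU,G_U))$ in place of $\La$ and $h$. Hence
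\[
\iint|Du|^q\,dz\le C\iint\big(h^q+N(DU,G_U)^q\big)\,dz.
\]
Take the infimum over $(U,G_U)$.\qed

\subsection{Proof of Theorem \ref{T1}}
With $(U,G_U)$ as above, replace $\A(z,\xi)$ by $\A(z,\xi+DU(z))-G_U(z)$. The new map is monotone and, by Lemma \ref{shift}, satisfies \eqref{struct} with data in $L^q$. Adding $U$ to a solution of the new problem with zero initial value gives a solution of the original problem. So we may assume that $u_0=0$. Define
\begin{equation}\label{Ak}
\A_k(z,\xi):=\begin{cases}\A(z,\xi)&\text{if }h(z)\le k,\\|\xi|^{p-2}\xi&\text{if }h(z)>k.\end{cases}
\end{equation}
Then $\A_k$ is monotone and satisfies \eqref{struct} with the bounded function $h\chi_{\{h\le k\}}$.

The theory of monotone operators \cite[Chapter 2]{Lions}, applied in the closure of $\V$ in $W^{1,p}\cap L^2$, gives a weak solution $U_k$ for $\A_k$ with $\kappa=0$ and zero initial value. By Proposition \ref{apriori},
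\begin{equation}\label{Uk}
\iint N\big(DU_k,\A_k(\cdot,DU_k)\big)^q\,dz\le C\iint h^q\,dz.
\end{equation}
Pass to a subsequence along which $U_k$ and $G_k=\A_k(\cdot,DU_k)$ converge weakly. We have $G_k=\A(\cdot,DU_k)$ outside the set $\{h>k\}$, whose measure tends to zero. By Proposition \ref{limit} with $B=0$, the limit is a very weak solution.\qed

\subsection{Proof of Theorem \ref{T3}(i)}
We split the velocity into a rough part and a part of finite energy, following the idea of C.~P.~Calder\'on \cite{Cal}.

Fix $\beta\in(2p',p_\#)$, and assume that $\ve_0\le\ve(\beta)$ with $\ve(\beta)$ from Lemma \ref{emb}. Let $\A_k$ be given by \eqref{Ak}, and let $U_k$ be the weak solution for $\A_k$ with $\kappa=0$ and zero initial value. By \eqref{Uk} and Lemma \ref{emb}, $U_k$ is bounded in $L^q(0,T;V_q)\cap L^\beta(Q_T)$. Since $p>2$, the maps $\A_k$ satisfy \eqref{umono} uniformly in $k$.

Let $u_k\in L^p(0,T;V_p)\cap L^\infty(0,T;X_2)$ be a weak solution of \eqref{fluid} for $\A_k$, with $\kappa=1$ and initial value $u_0$. It exists by \cite{Lions,DRW}. The difference $y_k=u_k-U_k$ lies in $L^p(0,T;V_p)$, and $\partial_ty_k\in L^{p'}(0,T;V_p^*)$ by \eqref{GN}. We test the difference of the two equations with $y_k$ and use $\int_\Om((u_k\cdot\nabla)y_k)\cdot y_k\,dx=0$. This gives
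\[
\frac12\|y_k(\tau)\|_2^2+c\iint_{Q_\tau}|Dy_k|^p\,dz\le\frac12\|u_0\|_2^2+\iint_{Q_\tau}|U_k|\,|u_k|\,|\nabla y_k|\,dz .
\]
Put $Y_k=\sup_t\|y_k(t)\|_2^2+\iint|Dy_k|^p\,dz<\infty$. In the rest of this proof, $C$ may depend on the data but not on $k$. By H\"older's inequality and \eqref{GN}, the last integral is at most
\[
\|U_k\|_{2p'}\big(\|U_k\|_{2p'}+\|y_k\|_{2p'}\big)\|\nabla y_k\|_p\le C\Big(1+Y_k^{\frac{n+p}{p(n+2)}}\Big)Y_k^{\frac1p}.
\]
Since $p>2$, we have $\frac{n+p}{p(n+2)}+\frac1p<1$. Hence $Y_k\le C$.

It follows that $u_k$ is bounded in $L^q(0,T;V_q)\cap L^\beta(Q_T)$, and that $G_k=\A_k(\cdot,Du_k)-u_k\otimes u_k$ is bounded in $L^{q/(p-1)}$. Along a subsequence, both converge weakly. By Lemma \ref{comp}(i) with $m=q/a$, we also have $u_k\to u$ in measure. Therefore $G_k-\A(\cdot,Du_k)\to-u\otimes u$ in measure, and Proposition \ref{limit} shows that $u$ is a very weak solution.\qed

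\subsection{Proof of Theorem \ref{T3}(ii)}
We first show that for every $\delta>0$ there is a constant $C_\delta$, which may depend on $u$, such that
\begin{equation}\label{conv}
|u|^{\frac2{p-1}}\le C_\delta+\delta\,M(Du)\qquad\text{a.e. in }Q_T.
\end{equation}
Put $\eta_k=\operatorname{ess\,sup}_t\|(|u(t)|-k)_+\|_2$ and $\theta=\frac{2n}{(n+2)(p-1)}$. By Lemma \ref{hed},
\[
|u|^{\frac2{p-1}}\le Ck^{\frac2{p-1}}+C\eta_k^{2\theta/n}M(Du)^\theta .
\]
If $p>p_c$, then $\theta<1$, and we take $k=0$ and apply Young's inequality. If $p=p_c$, then $\theta=1$, and $\eta_k\to0$ as $k\to\infty$ because $u([0,T])$ is compact in $L^2$. This proves \eqref{conv}. In particular, the flux $G=\A(\cdot,Du)-u\otimes u$ satisfies $N(Du,G)\in L^{p-\ve_0}$.

\begin{description}
\item[Case $u_0\in\I_q$:] Let $(U,G_U)$ be a flow with initial value $u_0$ and $N(DU,G_U)\in L^q$. Put $\tilde u=u-U$ and $\tilde G=G-G_U$. Apply Lemma \ref{shift} with $\eta=DU$ and $\zeta=G_U+u\otimes u$, and then use \eqref{conv} with $\delta$ small. We obtain
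\[
N(D\tilde u,\tilde G)^p\le\La_*\tilde G:D\tilde u+\big(\tilde h+\delta_0M(D\tilde u)\big)^p,
\]
where $\tilde h=C\big(h+N(DU,G_U)+M(DU)+C_\delta\big)\in L^q$. Proposition \ref{apriori} gives $D\tilde u\in L^q(Q_T)$, and hence $Du\in L^q(Q_T)$.

\item[Case of arbitrary $u_0$:] We remove the initial value by a change of variables that preserves the structure. Extend $u$ by zero in space and put $W=2D(\Gamma*u)$, so that $\dv W=u$. Since $u\in L^\infty(0,T;L^2)$, Young's convolution inequality gives $W\in L^\infty(0,T;L^m(\Om))$ whenever $\frac1m>\frac12-\frac1n$. For small $\ve_0$, this includes $m=\frac q{p-1}$.

Let $t(s)=\frac{s^{p-1}}{p-1}$, and define $\hat T$ by $t(\hat T)=T$. For $0<s<\hat T$, set
\[
\hat u(x,s)=s\,u(x,t(s)),\qquad\hat G(x,s)=s^{p-1}G(x,t(s))+W(x,t(s)).
\]
Since $t'(s)=s^{p-2}$, the pair $(\hat u,\hat G)$ is a flow on $\Om\times(0,\hat T)$ with zero initial value. Concerning its integrability, note that $s^m\,ds=s^{m+2-p}\,dt$, and that $s^{m+2-p}$ is bounded for $m\ge p-\ve_0$. Thus $N(D\hat u,\hat G)\in L^{p-\ve_0}$, and $sh(x,t(s))$ belongs to $L^q$.

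Multiplying \eqref{struct} by $s^p$ shows that the pair $(sDu,s^{p-1}\A(\cdot,Du))$ satisfies the same inequality, with $sh$ in place of $h$. Apply Lemma \ref{shift} with $\eta=0$ and $\zeta=s^{p-1}u\otimes u-W$, and then use \eqref{conv} with $\delta$ small. We obtain
\[
N(D\hat u,\hat G)^p\le\La_*\hat G:D\hat u+\big(\hat h+\delta_0M(D\hat u)\big)^p,\qquad\hat h=C\big(sh+\hat TC_\delta+|W|^{\frac1{p-1}}\big)\in L^q .
\]
The constants of Proposition \ref{apriori} do not depend on the length of the time interval. Hence $D\hat u\in L^q$, which means that
\[
\iint_{Q_T}t^{\frac{q+2-p}{p-1}}\,|Du|^q\,dz<\infty .
\]
\end{description}
This completes the proof of Theorem \ref{T3}.\qed

\end{document}
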